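# The Space Complexity of Set Agreement Is n − k + 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** In *k-set agreement*, $n$ asynchronous processes must decide on at most $k$ of their input values. This paper addresses the number of read/write registers that the task requires. For obstruction-free protocols, earlier work placed this number between $\lceil n/k\rceil$ and $n-k+1$, and Ellen, Gelashvili, and Zhu conjectured that the upper bound is optimal. As main result, we prove their conjecture. The lower bound allows process identifiers, unbounded registers, atomic snapshots, and randomization. Its key ingredient is a semantics in which pending steps can be finished or undone, on which we carry out a covering argument in homology. We also give a $k$-obstruction-free protocol with $n-k+1$ registers. Hence the space complexity of $x$-obstruction-free $k$-set agreement is exactly $n-k+1$ for all $1\le x\le k<n$.

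## 1. Introduction

This paper concerns the *space complexity* of agreement in asynchronous shared memory. In $k$-set agreement [Cha93], each of $n>k$ processes has an input. Every decided value must be an input, and at most $k$ distinct values may be decided. The case $k=1$ is *consensus*.

The task has no deterministic wait-free solution from registers [BG93, HS99, SZ00]. It becomes solvable with randomization, or under *obstruction-freedom*, which requires a process to decide when it runs alone. More generally, it has *$x$-obstruction-free* solutions, which terminate whenever at most $x\le k$ processes keep running [YNG98]. The question is how many registers such solutions need.

For consensus, the answer is $n$. A lower bound of $\Omega(\sqrt n)$ [FHS98] was raised to $n-1$ by Zhu [Zhu16], and then to $n$ by Ellen, Gelashvili, and Zhu [EGZ18]. For general $k$ and $x$, the best known lower bound [EGZ18] and upper bound [BRS15] are
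$$\Big\lfloor \frac{n-x}{k+1-x}\Big\rfloor+1\qquad\text{and}\qquad n-k+x .$$
For $x=1$ these are $\lceil n/k\rceil$ and $n-k+1$, and [EGZ18] conjectures that the latter is optimal. The gap is wide: for $k=n/2$, the bounds are $2$ and $n/2+1$.

The difficulty is to combine two kinds of argument. Space lower bounds use *covering* [BL93]: they build a single execution in which processes are poised to overwrite every trace of another process. Lower bounds for set agreement use topology: they consider a $k$-dimensional family of executions. We need to cover registers throughout such a family, with no more processes than a single execution would take.

**Contributions.** We obtain the following results.

1. We prove that every solo-terminating protocol for $k$-set agreement has an execution that writes to at least $n-k+1$ registers (Theorem 3.11). This includes obstruction-free and randomized wait-free protocols.
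2. We give a $k$-obstruction-free protocol for $k$-set agreement with $n-k+1$ registers (Theorem 3.15). The previous bound under this progress condition was $n$.
3. We thereby determine the space complexity for all $1\le x\le k<n$ (Corollary 3.16). For $x>1$, it is strictly smaller than that of *repeated* set agreement, which needs $n-k+x$ registers [DFKR15].

The proofs are self-contained, and their topological part needs only linear algebra over $\mathbb F_2$.

**Organization.** Section 2 introduces protocols, their reversible semantics, and the associated chain complexes. Section 3 proves both bounds. Section 4 discusses their scope and related work, and Section 5 concludes.

## 2. Protocols with Reversible Steps

We use two semantics. The *atomic* semantics is the standard one. The *decoupled* semantics is a proof device: it separates the start of a step from its end, and lets a started step be undone.

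### 2.1 Protocols and Their Atomic Semantics

Let $P=\{1,\dots,n\}$ be the set of processes, and let $R$ be a possibly infinite set of registers. A *memory* $\mu$ assigns a value to each register; the initial memory is fixed. Each process has its own set of *local states*, which are of three kinds.

- A *write state* specifies a register $r$, a value $v$, and a successor state. We say that it *covers* $r$.
- A *read state* $\sigma$ specifies a set $\delta(\sigma,\mu)$ of possible successors for each memory $\mu$.
- A *decided state* specifies a decision value and has no successor.

Read states account for reads, snapshots of the entire memory, and local choices such as coin flips. Any protocol takes this form once its local choices are made into separate steps.

A *configuration* consists of a memory and a local state for each process. A *step* takes one process to a successor state, and updates the memory if it is a write. An *execution* is a sequence of steps, from an initial configuration unless stated otherwise.

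**Definition 2.1 (Progress and Space).**

- A protocol is *solo-terminating* if, from every reachable configuration and for every $p$, some finite sequence of steps of $p$ alone takes $p$ to a decided state.
- It is *$x$-obstruction-free* if it is deterministic and has no infinite execution in which at most $x$ processes take infinitely many steps.
- It *uses at most $m$ registers* if no execution writes to more than $m$ distinct registers.

Both $x$-obstruction-free and randomized wait-free protocols are solo-terminating (cf. [FHS98]).

It is convenient to have a single initial configuration. Given a protocol $\Pi$ and a nonempty set $V$ of inputs, let $\Pi_V$ be the protocol in which each process starts in a new read state, whose successors are its initial states with inputs in $V$. Deleting these first steps turns an execution of $\Pi_V$ into an execution of $\Pi$ with inputs in $V$. Thus $\Pi_V$ inherits solo termination and the bound on registers. If $\Pi$ solves $k$-set agreement, then every execution of $\Pi_V$ decides at most $k$ values, all in $V$.

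Up to and including Theorem 3.9, we fix a solo-terminating protocol with a single initial configuration $o$.

### 2.2 A Decoupled Semantics

**Definition 2.2 (Cells and Moves).** A *cell* $c$ consists of a memory $\mu$ and an *entry* $c_q$ for each process $q$. The entry is either a local state, in which case $q$ is *idle*, or a *pending step* $(\sigma,\sigma',e)$, in which case $q$ is *busy*. The *effect* $e$ is either a pair $(r,v)$, making the step a *pending write* to $r$, or the symbol $\circ$, making it *silent*. A process $q$ has three kinds of *moves*.

- **(Start)** Let $c_q=\sigma$. If $\sigma$ writes $v$ to $r$ with successor $\sigma'$, the entry becomes $(\sigma,\sigma',(r,v))$; we denote the resulting cell by $s_qc$. If $\sigma$ is a read state and $\sigma'\in\delta(\sigma,\mu)$, the entry may become $(\sigma,\sigma',\circ)$.
- **(Undo)** The entry $(\sigma,\sigma',e)$ becomes $\sigma$. The resulting cell is $u_qc$.
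- **(Finish)** The entry $(\sigma,\sigma',e)$ becomes $\sigma'$. If $e=(r,v)$, then $\mu(r)$ becomes $v$, and every pending write to $r$ of a process *smaller than* $q$ becomes silent; we call such a move an *effective write* to $r$. The resulting cell is $f_qc$.

A cell is *reachable* if it is obtained from $o$ by moves. Cells without busy processes are just configurations. We call $u_qc$ and $f_qc$ the *faces* of $c$ in direction $q$.

**Example 2.3.** Suppose that processes 1 and 2 have pending writes of $a$ and $b$ to the same register in a cell $c$. If 1 finishes first and 2 second, the register ends with $b$. If 2 finishes first, the write of 1 becomes silent, and the register again ends with $b$. We may thus picture $c$ as a square. Its side $f_2c$ joins two configurations that differ only in the state of process 1.

**Lemma 2.4 (Square).** *If $q\ne q'$ are busy in $c$, then each of $u_q,f_q$ commutes on $c$ with each of $u_{q'},f_{q'}$.*

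*Proof.* Let $q<q'$. The moves interact only if both processes have pending writes to the same register $r$. The result of $u_q$ does not depend on the effect of $q$, and moves of $q$ do not alter the entry of $q'$. This leaves the pair $f_q,f_{q'}$. In either order, $r$ ends with the value of $q'$, and all remaining writes to $r$ pending below $q'$ become silent. ∎

The next lemma relates the two semantics.

**Lemma 2.5 (Atomicity).** *If a sequence of moves leads from $o$ to a configuration $c$, then some execution leads from $o$ to $c$ and consists exactly of the steps finished in that sequence.*

*Proof.* Discard the undone steps, and place the finished ones in time as follows. A read step is placed at its start. An effective write is placed at its finish. A write that became silent is placed immediately before the effective write that silenced it, with ties broken arbitrarily.

Each step is placed between its start and its finish, so the steps of each process keep their order. Each silenced write is overwritten before any read takes place. By induction, the steps placed up to any given move yield the memory of the cell after that move. Hence every read sees the memory from which its successor was chosen, and the execution ends in $c$. ∎

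Undoing all pending steps of a reachable cell changes neither its memory nor its idle entries. By Lemma 2.5, the result is a reachable configuration. Solo termination therefore gives the following.

**(Solo)** If $p$ is idle in a reachable cell, then $p$ can reach a decided state by alternately starting and finishing steps of its own.

Once a process $p$ is fixed, we write $c[e]$ for $c$ with the entry of $p$ replaced by $e$. Other processes neither inspect nor alter an idle or silent entry, which gives a second property.

**(Ind)** If each of $c_p$ and $e$ is a local state or a silent step, then every move of a process $q\ne p$ that applies to $c$ also applies to $c[e]$, and it commutes with the replacement.

### 2.3 Chain Complexes

Let $Q\subseteq P$ be nonempty. A set $Y$ of reachable cells is *$Q$-closed* if it is closed under all moves of processes in $Q$. Unions and intersections of $Q$-closed sets are $Q$-closed.

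A *$d$-chain* is a finite sum, over $\mathbb F_2$, of cells of $Y$ in which exactly $d$ processes of $Q$ are busy. The *boundary* is the linear map given by
$$\partial c=\sum_{q\in Q\text{ busy in }c}(u_qc+f_qc).$$
By Lemma 2.4, $\partial\partial=0$.

Let $\mathrm{cov}_Q(c)$ be the set of registers covered by the idle processes of $Q\setminus\{\min Q\}$. Leaving out $\min Q$ is what will give us the last register of the bound.

**Definition 2.6 (Settled Cells).** Let $H\subseteq R$. A cell $c$ is *$(Q,H)$-settled* if some idle process of $Q$ has decided in $c$, or if $\mathrm{cov}_Q(c)\not\subseteq H$. We write $A(Y,Q,H)$ for the complex of chains modulo settled cells.

This is well defined because faces preserve idle entries, so faces of settled cells are settled. Concretely, $A(Y,Q,H)$ has the unsettled cells as a basis, and its boundary omits settled faces.

A *cycle* is a chain with boundary zero. Two chains are *homologous* if their sum is a boundary. A complex is *exact in degree $d$* if every $d$-cycle is a boundary; this holds trivially for $d<0$.

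If $Z\subseteq Y$ is $Q$-closed, then $A(Z,Q,H)$ is a subcomplex of $A(Y,Q,H)$. If $K\subseteq H$, deleting the cells with $\mathrm{cov}_Q(c)\not\subseteq K$ is a *projection* $A(Y,Q,H)\to A(Y,Q,K)$ that commutes with $\partial$.

## 3. Main Results

We proceed in four steps.

a) We show how to move a cycle onto cells in which many registers are covered (§3.1).

b) We show that such a cycle is a boundary, by hiding a solo execution behind the covering writes (§3.2).

c) We combine these facts by induction on the number of processes, and derive the lower bound (§3.3).

d) We give a matching protocol (§3.4).

### 3.1 Covering

Suppose that a path joins a configuration covering only $r$ to one covering only $r'$, and that an idle process covers one of the two along every edge. Then some configuration on the path covers both. The next lemma extends this observation to all dimensions.

Call a chain *$t$-wide* if $|\mathrm{cov}_Q(c)|\ge t$ for each of its cells $c$. The zero chain is $t$-wide for every $t$.

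**Lemma 3.1 (Covering).** *Let $Y$ be $Q$-closed. Suppose that, for every finite $K\subseteq R$, the complex $A(Y,Q,K)$ is exact in all degrees below $|Q|-|K|$. Let $H\subseteq R$, $t\ge0$, and $d\le |Q|-t$. Then every $d$-chain of $A(Y,Q,H)$ with $t$-wide boundary is homologous to a $t$-wide chain.*

*Proof.* By induction on $t$, for all $H$ and $d$ at once. The case $t=0$ is trivial.

Let $\eta$ be a $d$-chain with $(t+1)$-wide boundary, where $d\le|Q|-t-1$. By induction, we may assume that $\eta$ is $t$-wide. For $K\subseteq H$ of size $t$, let $\eta_K$ be the sum of the cells of $\eta$ with $\mathrm{cov}_Q(c)=K$. Only finitely many $\eta_K$ are nonzero, and we consider only those.

The chain $\eta_K$ is the projection of $\eta$ to $A(Y,Q,K)$. It is a cycle there, because $\partial\eta$ projects to zero. Since $d<|Q|-|K|$, we have $\eta_K=\partial\theta_K$ in $A(Y,Q,K)$ for some $\theta_K$.

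Now $\theta_K$ has degree $d+1\le|Q|-t$ and a $t$-wide boundary. By induction, applied in $A(Y,Q,K)$, we may choose $\theta_K$ to be $t$-wide. All its cells then satisfy $\mathrm{cov}_Q(c)=K$.

Regard $\theta_K$ as a chain of $A(Y,Q,H)$. There its boundary is $\eta_K$ plus cells with $\mathrm{cov}_Q(c)\supsetneq K$. Hence $\eta+\sum_K\partial\theta_K$ is $(t+1)$-wide. ∎

We shall also need to cut a cycle into pieces. This is a Mayer–Vietoris argument.

**Lemma 3.2 (Splitting).** *Let $Y$ be $Q$-closed, and suppose that $A(Z,Q,H)$ is exact in degree $d-1$ for every $Q$-closed $Z\subseteq Y$. Let $Z_1,\dots,Z_t\subseteq Y$ be $Q$-closed. Then every $d$-cycle supported on $Z_1\cup\dots\cup Z_t$ is a sum of $d$-cycles, each supported on one $Z_i$.*

*Proof.* By induction, it suffices to take $t=2$. Write the cycle as $\alpha_1+\alpha_2$, with $\alpha_i$ supported on $Z_i$. Then $\partial\alpha_1=\partial\alpha_2$ is a $(d-1)$-cycle supported on $Z_1\cap Z_2$. It equals $\partial\eta$ for some $\eta$ supported there. The required cycles are $\alpha_1+\eta$ and $\alpha_2+\eta$. ∎

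### 3.2 Hiding

Throughout this subsection, $Y$ is $Q$-closed, $|Q|\ge2$, and $H$ is finite. We say that $Y$ is *confined to $H$* if no idle process in any cell of $Y$ covers a register outside $H$. A process $p\in Q$ is *removable* if either

- $p$ is the second smallest element of $Q$, or
- $p=\min Q$ and $Y$ is confined to $H$.

Fix a removable $p$, and let $Q'=Q\setminus\{p\}$. Call a local state *terminal* if it is decided or covers a register outside $H$. In both cases above, a cell of $Y$ is $(Q,H)$-settled if and only if it is $(Q',H)$-settled or $p$ is idle in a terminal state.

Consequently, a $d$-chain of $A(Y,Q,H)$ decomposes as $\alpha=\alpha_0+\alpha_1$, where $p$ is idle and nonterminal in $\alpha_0$, and busy in $\alpha_1$. These are chains of $A(Y,Q',H)$, of degrees $d$ and $d-1$. Writing $\partial'$ for the boundary of that complex, and omitting settled cells, we have
$$\partial\alpha=\partial'\alpha_0+(u_p+f_p)\alpha_1+\partial'\alpha_1. \tag{1}$$

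**Lemma 3.3 (Idling).** *Let $Z\subseteq Y$ be a $Q'$-closed set of cells in which $p$ is busy, with $A(Z,Q',H)$ exact in degree $d-1$. Let $\alpha$ be a $d$-cycle of $A(Y,Q,H)$ with $\alpha_1$ supported on $Z$. Then $\alpha$ is homologous to a cycle each of whose cells either occurs in $\alpha_0$ or has the form $u_pc$ or $f_pc$ with $c\in Z$. This cycle is also a cycle of $A(Y,Q',H)$.*

*Proof.* By (1), $\partial'\alpha_1$ is the part of $\partial\alpha$ in which $p$ is busy, so it is zero. Hence $\alpha_1=\partial'\eta$ for some $\eta$ supported on $Z$. Then $\alpha+\partial\eta=\alpha_0+(u_p+f_p)\eta$. The last claim follows from (1), since $p$ is idle in this cycle. ∎

We now introduce our counterpart of a block write. An *overwrite* at $c$ is a sequence $\omega$ of moves from $c$ such that

- every move is by a process of $Q$ greater than $p$;
- no read step is started; and
- every register of $H$ receives an effective write.

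Registers outside $H$ may be written too. We denote the resulting cell by $\omega(c)$.

**Lemma 3.4 (Overwrite).** *Let $\omega$ be an overwrite at $c$, and suppose that $p$ has no pending write outside $H$ in $c$. Let $c'$ be obtained from $c$ by zero or more moves of $p$, none of which starts a write outside $H$. Then $\omega$ is an overwrite at $c'$, and*
$$\omega(c')=\omega(c)[e],$$
*where $e$ is the entry $c'_p$, made silent if it is a pending write.*

*Proof.* The cells $c$ and $c'$ can differ only in (i) the entry of $p$, (ii) the contents of $H$, and (iii) whether writes to $H$ pending at processes smaller than $p$ have become silent.

Since $\omega$ starts no read, its applicability and its effective writes depend only on the entries of processes greater than $p$. These agree in $c$ and $c'$ and evolve identically. So $\omega$ is an overwrite at $c'$, and it creates no new differences.

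The effective write to $r\in H$ removes the differences (ii) and (iii) that concern $r$. It also silences a pending write of $p$ to $r$. The entry of $p$ is otherwise unchanged. ∎

The next lemma performs an overwrite on a whole cycle.

**Lemma 3.5 (Flush).** *Let $\alpha$ be a cycle of $A(Y,Q,H)$. Suppose that, in each of its cells, every register of $H$ is covered by an idle process of $Q$ greater than $p$. Then $\alpha$ is homologous to a cycle whose cells all have the form $\omega(c)$, where $c$ occurs in $\alpha$ and $\omega$ is an overwrite at $c$.*

*Proof.* For $q\in Q$ with $q>p$, define a linear map $h_q$ by $h_qc=s_qc$ if $q$ is idle in $c$ and covers a register of $H$, and $h_qc=0$ otherwise. Such a process is not the reason for a cell being settled, so $h_q$ is well defined on $A(Y,Q,H)$. The map
$$\Phi_q=\mathrm{id}+\partial h_q+h_q\partial$$
sends each cycle to a homologous cycle. We compute it on a cell $c$, before omitting settled cells. There are three cases.

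- If $q$ is busy, then $\Phi_qc=c+h_qu_qc+h_qf_qc$.
- If $q$ is idle and covers no register of $H$, then $\Phi_qc=c$.
- If $q$ is idle and covers $r\in H$, then $u_qs_qc=c$. Moreover, $s_q$ commutes with every $u_{q'}$, and it commutes with $f_{q'}$ unless $q'>q$ has a pending write to $r$. Summing over these exceptional $q'\in Q$, we obtain
$$\Phi_qc=f_qs_qc+\sum_{q'}\big(f_{q'}s_qc+s_qf_{q'}c\big).$$

In all cases, each term arises from $c$ by moves of processes of $Q$ greater than $p$. No read is started, and idle processes other than $q$ are left untouched. In the third case, each term involves an effective write to $r$.

Apply the maps $\Phi_q$ to $\alpha$ in succession, each once. A process $q$ that covers $r\in H$ in a cell of $\alpha$ still does so in every descendant of that cell when $\Phi_q$ is applied. Hence each final term arises by an overwrite. ∎

We can now state the central lemma.

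**Lemma 3.6 (Hiding).** *Suppose that $A(Z,Q',H)$ is exact in degree $d-1$ for every $Q'$-closed $Z\subseteq Y$. Let $\alpha$ be a $d$-cycle of $A(Y,Q,H)$ such that, in each of its cells,*

- *every register of $H$ is covered by an idle process of $Q$ greater than $p$, and*
- *$p$ has no pending write outside $H$.*

*Then $\alpha$ is a boundary.*

*Proof.* A *route* is a sequence $\gamma=\sigma_0,\dots,\sigma_\ell$ of local states of $p$, with $\ell\ge0$ and $\sigma_\ell$ terminal. Put $e_i=(\sigma_{i-1},\sigma_i,\circ)$ and
$$Y_\gamma=\{c\in Y: c_p=\sigma_0\text{ and }c[e_i]\in Y\text{ for }1\le i\le\ell\}.$$
Let $S$ be the union of all the sets $Y_\gamma$. Let $S^+$ consist of the cells $c\in Y$ in which $c_p$ is a silent step $(\sigma,\sigma',\circ)$ with $c[\sigma],c[\sigma']\in S$. By (Ind), the sets $Y_\gamma$, $S$, and $S^+$ are $Q'$-closed. The proof has three steps.

*Step 1: overwrites lead into $S\cup S^+$.* Let $\omega$ be an overwrite at $c\in Y$, and suppose first that $p$ is idle in $c$. By (Solo), we can run $p$ alone from $c$ until it first reaches a terminal state. This run starts no write outside $H$. Let $\gamma$ be its sequence of states, and let $b_i\in Y$ be the cell just after its $i$-th step is started. By Lemma 3.4,
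$$\omega(c)[e_i]=\omega(b_i)\in Y.$$
Thus $\omega(c)\in Y_\gamma\subseteq S$.

Suppose instead that $p$ is busy in $c$, with no pending write outside $H$. By Lemma 3.4, the entry of $p$ in $\omega(c)$ is silent, and the faces of $\omega(c)$ in direction $p$ are $\omega(u_pc)$ and $\omega(f_pc)$. Both lie in $S$ by the idle case. Thus $\omega(c)\in S^+$.

*Step 2: reduction to a single route.* By Lemma 3.5 and Step 1, $\alpha$ is homologous to a cycle supported on $S\cup S^+$. By Lemma 3.3 with $Z=S^+$, it is homologous to a cycle $\beta$ supported on $S$, which is also a cycle of $A(Y,Q',H)$.

Being finite, $\beta$ is supported on finitely many sets $Y_\gamma$, each with $\sigma_0$ nonterminal. Lemma 3.2, applied to $Q'$, gives $\beta=\sum_\gamma\beta_\gamma$, where $\beta_\gamma$ is supported on $Y_\gamma$ and $\partial'\beta_\gamma=0$.

*Step 3: following the route.* Let $\zeta=\sum_{i=1}^{\ell}\beta_\gamma[e_i]$. By the definition of $Y_\gamma$, this is a $(d+1)$-chain of $A(Y,Q,H)$. By (Ind), $\partial'\zeta=0$. Hence (1) gives
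$$\partial\zeta=\sum_{i=1}^{\ell}\big(\beta_\gamma[\sigma_{i-1}]+\beta_\gamma[\sigma_i]\big)=\beta_\gamma+\beta_\gamma[\sigma_\ell]=\beta_\gamma,$$
because $\sigma_\ell$ is terminal. So every $\beta_\gamma$ is a boundary, and therefore $\alpha$ is one. ∎

### 3.3 The Lower Bound

**Proposition 3.7.** *For every nonempty $Q$, every $Q$-closed $Y$, and every finite $H$, the complex $A(Y,Q,H)$ is exact in all degrees $d<|Q|-|H|$.*

*Proof.* By induction on $|Q|$.

For $Q=\{q\}$, we show exactness in degree $0$ for every $H$. Let $q$ be idle and undecided in $c\in Y$, and run $q$ to a decision using (Solo). The cells of this run in which $q$ is busy form a chain whose boundary is $c$, modulo a settled cell.

Now let $|Q|\ge2$, let $p$ be the second smallest element of $Q$, and let $Q'=Q\setminus\{p\}$. Let $\alpha$ be a $d$-cycle, where $d\le|Q'|-|H|$. By induction, $A(Z,Q',H)$ is exact in degree $d-1$ for every $Q'$-closed $Z$.

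Let $Y^0$ be the set of cells of $Y$ in which $p$ is idle and nonterminal, and let $Y^1$ be the set in which $p$ is busy. Both are $Q'$-closed. By (1), $A(Y^0,Q',H)$ is a subcomplex of $A(Y,Q,H)$. By Lemma 3.3 with $Z=Y^1$, we may assume that $\alpha$ lies in this subcomplex.

The induction hypothesis lets us apply Lemma 3.1 to $Y^0$ and $Q'$, with $t=|H|$. We may thus also assume that $\mathrm{cov}_{Q'}(c)=H$ for every cell of $\alpha$. All processes of $Q'\setminus\{\min Q'\}$ are greater than $p$, so Lemma 3.6 applies. ∎

In this induction, $\min Q$ never had to cover a register. We can therefore hide it too, which gains one degree.

**Proposition 3.8.** *Let $H$ be finite and nonempty, and let $Y$ be $Q$-closed and confined to $H$. Then $A(Y,Q,H)$ is exact in all degrees $d\le|Q|-|H|$.*

*Proof.* By induction on $|Q|$. The case $|Q|=1$ was covered in the previous proof.

Let $|Q|\ge2$ and $p=\min Q$, and let $\alpha$ be a $d$-cycle. By Proposition 3.7 and Lemma 3.1 with $t=|H|$, we may assume that $\mathrm{cov}_Q(c)=H$ for every cell of $\alpha$. The covering processes are greater than $p$. Also, $p$ has no pending write outside $H$, since undoing it would contradict confinement.

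Let $Q'=Q\setminus\{p\}$. Every $Q'$-closed $Z\subseteq Y$ is confined to $H$, and $d-1\le|Q'|-|H|$. By induction, $A(Z,Q',H)$ is exact in degree $d-1$. Hence Lemma 3.6 applies. ∎

Different executions may write to different sets of registers. The following theorem accounts for this.

**Theorem 3.9 (Exactness).** *Suppose that the protocol uses at most $m\ge1$ registers, and let $Y$ be the set of all reachable cells. Then $A(Y,P,R)$ is exact in all degrees $d\le n-m$.*

*Proof.* Let $c\in Y$, and let $K\subseteq\mathrm{cov}_P(c)$ have size $m$. We claim that the set of cells reachable from $c$ is confined to $K$.

Otherwise, take a sequence of moves from $o$, through $c$, to a cell $c'$ in which an idle process covers some $r\notin K$. Extend it by finishing all pending steps, and then letting each process in a write state start and finish its write. Every write that was poised in $c$ or in $c'$ has now been finished. By Lemma 2.5, some execution writes to all of $K\cup\{r\}$, a contradiction.

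Let $\alpha$ be a $d$-cycle. By Proposition 3.7 and Lemma 3.1, we may assume that it is $m$-wide. By the claim, $\mathrm{cov}_P(c)$ has size exactly $m$ for each cell $c$ of $\alpha$, and is the same for the faces of $c$. Hence, for each $K$, the cells of $\alpha$ with $\mathrm{cov}_P(c)=K$ form a cycle $\alpha_K$.

Let $Y_K$ be the set of cells reachable from those of $\alpha_K$. It is $P$-closed and confined to $K$, so $A(Y_K,P,K)=A(Y_K,P,R)$. By Proposition 3.8, $\alpha_K$ is a boundary in this subcomplex of $A(Y,P,R)$. ∎

The $(P,R)$-settled cells are exactly those in which some idle process has decided. To pass from exactness to disagreement, we use a chain version of the Knaster–Kuratowski–Mazurkiewicz lemma. For the rest of this subsection, chains are taken with $Q=P$, and settled cells are *not* omitted. We abbreviate $V\setminus\{v\}$ to $V-v$.

**Lemma 3.10.** *Let $D_0,\dots,D_k$ be sets of cells closed under faces. For each nonempty $V\subseteq\{0,\dots,k\}$, let $a_V$ be a $(|V|-1)$-chain supported on $\bigcup_{v\in V}D_v$, and put $a_\emptyset=0$. Suppose that $\partial a_V=\sum_{v\in V}a_{V-v}$, and that each $a_{\{v\}}$ has an odd number of cells. Then $D_0\cap\dots\cap D_k$ contains a configuration.*

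*Proof.* By induction on $k$; the case $k=0$ is immediate. For $V\subseteq\{0,\dots,k-1\}$, write $a_{V\cup\{k\}}=x_V+y_V$, with $x_V$ supported on $\bigcup_{v\in V}D_v$ and $y_V$ supported on $D_k$. Define
$$a'_V=\partial y_V+\sum_{v\in V}y_{V-v}=a_V+\partial x_V+\sum_{v\in V}x_{V-v}.$$
The two expressions agree by the formula for $\partial a_{V\cup\{k\}}$. They show that $a'_V$ is supported on $\bigcup_{v\in V}(D_v\cap D_k)$.

The first expression gives $a'_\emptyset=0$ and $\partial a'_V=\sum_{v\in V}a'_{V-v}$, because each $y_{V-v-w}$ occurs twice. Finally, $a'_{\{v\}}=\partial y_{\{v\}}+a_{\{k\}}$ has an odd number of cells, since the boundary of a $1$-chain has an even number. We conclude by applying the induction hypothesis to the sets $D_v\cap D_k$. ∎

**Theorem 3.11 (Lower Bound).** *Let $1\le k<n$. Every solo-terminating protocol for $k$-set agreement among $n$ processes has an execution that writes to at least $n-k+1$ distinct registers. This holds even if the inputs are restricted to $\{0,\dots,k\}$.*

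*Proof.* Suppose that such a protocol $\Pi$ uses at most $m=n-k$ registers. For nonempty $V\subseteq\{0,\dots,k\}$, let $Y_V$ be the set of reachable cells of $\Pi_V$. These protocols share the initial configuration $o$, and $Y_U\subseteq Y_V$ whenever $U\subseteq V$. Let $D_v$ be the set of cells of $Y_{\{0,\dots,k\}}$ in which some idle process has decided $v$.

Put $b_\emptyset=o$ and $a_\emptyset=0$. By induction on $|V|$, we construct a $|V|$-chain $b_V$ and a $(|V|-1)$-chain $a_V$, both supported on $Y_V$, such that every cell of $a_V$ has a decided process and
$$\partial b_V=a_V+\sum_{v\in V}b_{V-v}. \tag{2}$$

Let $z=\sum_{v\in V}b_{V-v}$. By (2) for smaller sets, $\partial z=\sum_{v\in V}a_{V-v}$. So $z$ represents a cycle of $A(Y_V,P,R)$, of degree $|V|-1\le k=n-m$. Theorem 3.9, applied to $\Pi_V$, yields $b_V$ and $a_V$.

Taking boundaries in (2) gives $\partial a_V=\sum_{v\in V}a_{V-v}$. The chain $a_{\{v\}}=\partial b_{\{v\}}+o$ has an odd number of cells. Since $\Pi_V$ decides only values in $V$, Lemma 2.5 shows that $a_V$ is supported on $\bigcup_{v\in V}D_v$.

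By Lemma 3.10, some configuration lies in every $D_v$. By Lemma 2.5, an execution reaches it. This execution decides $k+1$ values, a contradiction. ∎

### 3.4 A Matching Protocol

Let $m=n-k+1\ge2$ and $L=2n+2$. We first assume that the $m$ registers can be scanned atomically, and remove this assumption at the end.

Fix a total order on the input values. A *key* is a pair $(t,v)$ of a *round* $t\ge1$ and a value $v$. Keys are ordered lexicographically, with an extra least element $\bot$. Each register holds a key and a set of keys, initially $(\bot,\emptyset)$. Every process runs the following code.

```
seen := ∅
loop
    scan the m registers, and add the contents of their sets to seen
    if every key is ⊥ then κ := (1, input)
    else
        (t, v) := the largest key of a register
        if t > L and seen has at most k keys of round t − L then
            decide v and stop
        if every register has key (t, v) then κ := (t+1, v)
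        else κ := (t, v)
    add κ to seen
    write (κ, seen) to the first register whose scanned key is less than κ
```

A scan and the computation after it form one step. We say that the scan *selects* $v$ and, unless it decides, *produces* $\kappa$. The *top* of a configuration is the largest key of a register. A configuration is *uniform with* $\kappa\ne\bot$ if every register has key $\kappa$. Three facts follow from the code, the last by induction on the execution.

- **(F1)** If the top is not $\bot$, a produced key is at least the top and has the same value.
- **(F2)** For $t\ge1$, a key $(t+1,v)$ is first produced by a scan of a configuration that is uniform with $(t,v)$.
- **(F3)** A set written with key $(t,v)$ contains $(s,v)$ for all $1\le s\le t$.

With fewer registers than processes, information can be erased even after it has reached every register. We shall see that sustained erasure forces $m$ processes to give up values of their own, which already guarantees agreement.

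Fix an execution and a configuration $C$ in it, with top $\kappa\ne\bot$. A write after $C$ is *late* for $C$ if its process was already poised to perform it in $C$. A late write is *harmless* if its key is less than $\kappa$ and the top remains at least $\kappa$ from $C$ through the configuration just after that write. Other late writes are *harmful*.

**Lemma 3.12 (Counting).** *If there are $h$ harmful writes, then the scans after $C$ select at most $h+1$ values. In particular, if $m$ processes are undecided in $C$ and perform no harmful write, then the execution decides at most $k$ values.*

*Proof.* Let $\theta$ be the least top attained so far since $C$. We maintain a set $\Sigma$ of values with two properties:

1. every key of a register that is at least $\theta$ has its value in $\Sigma$;
2. every key produced after $C$ is at least $\theta$ and has its value in $\Sigma$.

Initially, $\Sigma$ consists of the value of $\kappa$. A scan selects a value in $\Sigma$, and preserves both properties by (F1). A write that is not late preserves them by property 2, and does not lower $\theta$. A harmless write has a key less than $\theta=\kappa$, and does not lower $\theta$ either.

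For a harmful write we add one value to $\Sigma$. If the write lowers $\theta$, we add the value of the new top; no register has a larger key. Otherwise, we add the value of the written key. This proves the first claim.

For the second, each of the other $n-m$ processes accounts for at most one value: either it has decided in $C$, or it has at most one late write. The total is at most $n-m+1=k$. ∎

Call an execution *bad* if it decides more than $k$ values.

**Lemma 3.13 (Monotonicity).** *In a bad execution:*

*a) No configuration with top other than $\bot$ has $m$ processes poised to scan.*

*b) After a configuration that is uniform with $\kappa$, at most $m-2$ writes have keys less than $\kappa$. Hence no later configuration is uniform with a smaller key.*

*Proof.* Part (a) follows from Lemma 3.12, since a process poised to scan has no late write.

For (b), we may assume that the uniform configuration $C$ directly follows a write, say by $q$. Suppose that $m-1$ later writes have keys less than $\kappa$, and consider the first $m-1$ of them. Up to and including the last of these, some register has a key at least $\kappa$. By (F1), all $m-1$ writes are therefore late, and they are harmless. They belong to distinct processes other than $q$, which is poised to scan in $C$. With $q$, these are $m$ processes as in Lemma 3.12, a contradiction. ∎

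**Lemma 3.14 (Persistence).** *Suppose that a bad execution has, for each $t$ with $\rho\le t\le\rho+2n$, a configuration $C_t$ that is uniform with $(t,a)$. Then every configuration from $C_{\rho+2n}$ onwards has a register whose set contains $(\rho,a)$.*

*Proof.* Call a register or a process *informed* if its set contains $(\rho,a)$. An informed process stays informed. Call a configuration *blank* if it has no informed register. By (F3), all registers are informed in each $C_t$. By Lemma 3.13(b), the $C_t$ occur in increasing order of $t$.

Suppose that some configuration after $C_t$ is blank, and let $D$ be the first one. Consider the last write to each register before $D$. These $m$ writes occur after $C_t$, and their sets omit $(\rho,a)$. Every scan between $C_t$ and $D$ informs its process. So the $m$ writes are late for $C_t$, and they belong to $m$ distinct processes that are uninformed in $C_t$. By Lemma 3.13(a), these processes are not all poised to scan in $D$. Hence one of them scans between its write and $D$, and becomes informed.

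Now consider the $n$ intervals from $C_t$ to $C_{t+2}$, for $t=\rho,\rho+2,\dots,\rho+2n-2$. Some process is informed in $C_\rho$, and each interval containing a blank configuration informs a new process. Thus some interval, say from $C_t$ to $C_{t+2}$, contains no blank configuration.

Suppose that a blank configuration occurs after this interval. Then the $m$ writes above occur after $C_{t+2}$, but their keys were produced before $C_t$. By (F2) and Lemma 3.13(b), these keys have rounds at most $t+1$. This contradicts Lemma 3.13(b) for $C_{t+2}$. ∎

**Theorem 3.15 (Upper Bound).** *For $1\le k<n$, there is a $k$-obstruction-free protocol for $k$-set agreement among $n$ processes with $n-k+1$ read/write registers.*

*Proof.* The value of every key is an input, so every decided value is an input.

*Agreement.* In a bad execution, choose a deciding scan whose top has the least round $t$, and let $\rho=t-L$. Let $a$ be any decided value. It occurs in a key of round at least $t$. By (F2), for each $1\le s<t$ there is a configuration $C_s$ that is uniform with $(s,a)$.

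The chosen scan follows a uniform configuration of round $t-1$, again by (F2). By Lemma 3.13(b), it therefore follows $C_{t-2}=C_{\rho+2n}$. By Lemma 3.14, its process learns $(\rho,a)$. As $a$ was arbitrary, that process knows more than $k$ keys of round $\rho$. So it does not decide, a contradiction.

*Termination.* Suppose that an infinite execution has at most $k$ processes taking infinitely many steps. Choose a configuration $C$ that directly follows a write by one of them, and after which only they take steps. At most $k-1$ writes are late for $C$. By Lemma 3.12, at most $k$ values are selected after $C$. Hence there is a $\rho_0\ge1$ such that at most $k$ keys are ever produced in each round $\rho\ge\rho_0$.

No scan after $C$ decides, so each sees a top of round less than $\rho_0+L$. Thus only finitely many distinct keys are written. Let $\kappa$ be the least key written infinitely often, and let $r$ be a register that receives it infinitely often. From some point on, the key of $r$ is always at least $\kappa$. But a process writes $\kappa$ to $r$ only after scanning a smaller key there, a contradiction.

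*Removing scans.* We use double collects [AAD+93]. Each write is tagged with the identifier of its process and a sequence number. A scan reads all registers repeatedly, until two consecutive passes agree. Its result is then the memory at a moment between those passes. So every execution induces an execution with atomic scans and the same decisions.

An infinite execution contains infinitely many writes: otherwise every running process would eventually complete a scan, and then write or decide. Its induced execution is therefore infinite too, and termination carries over. ∎

**Summing up,** a $k$-obstruction-free protocol is $x$-obstruction-free for every $x\le k$, and an $x$-obstruction-free protocol is solo-terminating. Theorems 3.11 and 3.15 thus give the following.

**Corollary 3.16.** *For all $1\le x\le k<n$, the space complexity of $x$-obstruction-free $k$-set agreement among $n$ processes is exactly $n-k+1$ registers.*

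## 4. Discussion and Related Work

### 4.1 Scope of the Bounds

The lower bound counts the registers written in one execution. It therefore also holds for protocols that choose their registers adaptively from an unbounded supply. It places no limit on local computation or on the length of solo executions. For randomized protocols, it assumes, as usual, that every execution decides at most $k$ values, all of them inputs.

The protocol of §3.4 uses unbounded registers. It needs identifiers only to implement scans.

### 4.2 Related Work

Covering arguments originate with Burns and Lynch [BL93]. Fich, Herlihy, and Shavit [FHS98] applied them to consensus and introduced solo termination. Gelashvili [Gel15] proved a linear bound for anonymous consensus, and Zhu [Zhu16] proved the bound $n-1$ in general.

The closest work is that of Ellen, Gelashvili, and Zhu [EGZ18]. In their reduction, $k+1$ simulators run disjoint groups of processes and insert hidden steps into the past of the simulated execution. Each covering simulator needs its own group of processes, which causes the division by $k$. Their bound equals $n-k+1$ when $x=k$ or $k=n-1$. Two of their ideas have counterparts here: Lemma 3.6 inserts hidden steps, and $\min Q$ plays a role like that of their directly simulated process. The difference is Lemma 3.1, which obtains covers throughout a family without partitioning the processes.

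Delporte-Gallet, Fauconnier, Kuznetsov, and Ruppert [DFKR15] proved that repeated $x$-obstruction-free $k$-set agreement needs $n-k+x$ registers. Their proof uses fresh instances of the task. Theorem 3.15 shows that their bound fails for a single instance when $x>1$.

Our protocol takes from Bouzid, Raynal, and Sutra [BRS15] the pattern of scanning, adopting a maximum, and advancing a round when the memory is uniform. Deciding after seeing at most $k$ values goes back to Yang, Neiger, and Gafni [YNG98]. What saves the extra $x-1$ registers is applying this test to a much earlier round, as justified by Lemmas 3.12–3.14.

Cells with pending steps are those of higher-dimensional automata [Pra91], whose homology was studied by Goubault and Jensen [GJ92]. Mezzina and Pérez [MP21] relate a decoupled reversible semantics to an atomic one for message-passing protocols. Lemma 2.5 is a statement of this kind for shared memory. Its placement of overwritten writes is familiar from multi-writer register constructions [VA86].

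## 5. Concluding Remarks

We have shown that $k$-set agreement among $n$ processes takes exactly $n-k+1$ registers, under every progress condition from obstruction-freedom to $k$-obstruction-freedom. The lower bound rests on Theorem 3.9, which does not mention the task: for any solo-terminating protocol with $m$ registers, the homology relative to the decided cells vanishes up to degree $n-m$.

**Extensions and Future Work.** Theorem 3.9 may apply to other tasks with homological obstructions. It gives no bound on the size of the chains involved, so it does not address approximate agreement, for which [EGZ18] proves a lower bound of $\lfloor n/2\rfloor+1$. Our argument also needs writes that return no information. It therefore does not extend directly to swap objects, whose space complexity was studied by Ovens [Ove23].
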